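# KPZ scaling for Galerkin approximations of the stochastic Burgers equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that spectral Galerkin approximations of the one-dimensional conservative stochastic Burgers equation have the Kardar–Parisi–Zhang (KPZ) exponents. The cutoff and the viscosity are fixed and arbitrary, and the flux is a general smooth function with non-zero effective curvature. The stationary height variance is of order $t^{2/3}$ and the bulk diffusivity is of order $t^{1/3}$. On a torus of length $L$ both cross over to diffusive behaviour at $t\asymp L^{3/2}$. The proof uses neither integrability nor monotonicity. For the quadratic flux we also prove an $N^{-1/2}$ error bound in law, relative to the size of the fluctuations, which is uniform in time and volume.

## 1. Introduction

Blömker and Jentzen [BJ] proved that spectral Galerkin approximations of the Burgers equation with additive white noise converge uniformly, at rate almost $N^{-1/2}$, on a fixed domain and time interval. In statistical physics the equation is used with conservative noise, at long times, in large volume, and with the cutoff fixed. It has been predicted since [FNS, vBKS, KPZ] that the cutoff and the form of the flux do not affect the scaling exponents in that regime. We prove this prediction.

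### 1.1 Results

Let $L\in\mathbb N$ and $\mathbb T=\mathbb R/L\mathbb Z$. Let $\Pi_M$ project onto the modes $e^{2\pi i jx/L}$ with $|j|\le ML$, and put $\Pi=\Pi_1$. For $\nu>0$ and a cylindrical Wiener process $W$, consider

$$dh_t=\big(\tfrac\nu2h_t''+\Pi\,G(h_t')\big)dt+\sqrt\nu\,\Pi\,dW_t. \tag{1.1}$$

Then $u_t=h_t'$ is the Galerkin approximation of $\partial_tu=\frac\nu2u''+\partial_xG(u)+\sqrt\nu\,\partial_x\dot W$. Any other cutoff or noise strength reduces to (1.1) by scaling.

We assume that $G$ is smooth and that all its derivatives grow at most polynomially. We start from $h_0=\Pi h$, where $h$ is a standard Brownian bridge on $\mathbb T$, normalised to have spatial mean zero. Then $u_t$ is stationary and $u_t(x)\sim N(0,2)$. With $\mathcal N$ a standard normal variable, put

$$G_j=\mathbb E\,G^{(j)}(\sqrt2\mathcal N),\qquad \lambda=G_2/2.$$

The height variance along the characteristic and the Green–Kubo diffusivity are

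$$\mathsf V(t)=\operatorname{Var}\big(h_t(-G_1t)-h_0(0)\big),\qquad \mathsf D(t)=\frac1{Lt}\operatorname{Var}\int_{\mathbb T}(h_t-h_0).$$

**Theorem 1.** Suppose $\lambda\ne0$, and let $\ell_t=\min(t^{2/3},L)$. There are $c,C>0$, depending only on $G$ and $\nu$, such that for all $t\ge1$ and all $L\in\mathbb N$,

$$c\,t\,\ell_t^{-1/2}\le \mathsf V(t)\le C\,t\,\ell_t^{-1/2},\qquad c\,\ell_t^{1/2}\le \mathsf D(t)\le C\,\ell_t^{1/2}.$$

In particular, $\mathsf V(t)\asymp t^{2/3}$ and $\mathsf D(t)\asymp t^{1/3}$ uniformly in $L\ge t^{2/3}$. The upper bounds also hold when $\lambda=0$.

For the second result, take $\nu=1$ and $G(a)=\lambda(a^2-2)$ with $0<\lambda\le1$. The untruncated equation has the Cole–Hopf solution

$$H_t=\tfrac1{2\lambda}\log Z_t+\big(\tfrac\lambda L+\tfrac{\lambda^3}3\big)t,\qquad dZ=\tfrac12Z''dt+2\lambda Z\,dW,\qquad Z_0=e^{2\lambda h}.$$

Let $\sigma_t^2=\operatorname{Var}(H_t(0)-H_0(0))$.

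**Theorem 2.** There is an absolute constant $C$ such that for all $L\in\mathbb N$, $t>0$, $\lambda\in(0,1]$ and $\theta\in\mathbb R$,

$$\Big|\mathbb Ee^{i\theta(h_t(0)-h_0(0))}-\mathbb Ee^{i\theta(H_t(0)-H_0(0))}\Big|\le C|\theta|(1+\lambda\sigma_t).$$

The equation with coupling $1$ and cutoff $N$ rescales to $\lambda=N^{-1/2}$. In its original units the bound is $C|\theta|N^{-1/2}(1+\sigma_t)$.

Consequently, the Galerkin and KPZ heights, divided by $\sigma_t$, have the same limit laws whenever $\sigma_t\to\infty$ and $\lambda\to0$, however slowly. For the KPZ equation on the line, the long-time limit is the Baik–Rains law [BCFV]. We do not prove convergence to that law at fixed $\lambda$.

### 1.2 Previous results

*Approximation.* Cui and Sun [CS] proved the rate of [BJ] in all moments. Gerencsér, Hsu and Steele [GHS] proved the sharp rate $1/2$ for the KPZ equation with mollified noise. Both results concern a fixed domain and time interval. Weak universality [HQ, GP] shows that models such as (1.1) approach the KPZ equation when the nonlinearity tends to zero, on times of order $\lambda^{-4}$.

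*Exponents.* Apart from exactly solvable models, the KPZ exponents were known in the following cases.

- The untruncated KPZ equation, on the line [BQS] and, for the height variance, on tori with $L\le\delta t^{2/3}$ [DGK]. Both proofs use the Cole–Hopf transform.
- Certain monotone particle systems [BKS] and monotone interacting diffusions with convex potentials [LNS].
- Finite-range exclusion, in the Laplace transform sense, by comparison with TASEP [QV1]. See also [QS].

For lattice gases with a general flux, the resolvent method gives only $t^{1/4}\lesssim\mathsf D(t)\lesssim t^{1/2}$, again in the Laplace transform sense [LQSY, QV2]. Obtaining the exponents for general models is described in [DGK] as a major open problem.

The model (1.1) has no comparison principle and no Cole–Hopf transform, and $G$ need not be convex. To our knowledge, Theorem 1 is new even for $G(a)=a^2$.

### 1.3 Method

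We replace the height by the explicit corrector

$$f(h)=\mathbb E_\beta\max(h+\beta-U),$$

where $\beta$ is an independent bridge and $U$ confines the maximiser to a window of length $\ell$. Three facts are combined.

1. The corrector is almost conserved by the untruncated quadratic transport (Lemma 6).
2. Its gradient, averaged at scale $r$, is controlled by planar Brownian motion in a wedge of angle $2\pi/3$ (Lemma 4).
3. Moving the cutoff changes the generator by an exact Gaussian divergence (Lemma 2).

Moving the cutoff through scale $r$ then costs $r^{1/4}$ for the quadratic part of $G$ and $r^{-1/4}$ for the rest. We send the first cutoff to small scales and the second to large scales, and both sums converge.

The functional $\mathbb E_\beta\log\int e^{h+\beta}$ and the wedge appear in [DGK] for the KPZ equation itself. Lemma 1 is the resolvent method of [KV, LQSY]. The change of cutoff is in the spirit of Polchinski's flow. The comparison in Theorem 2 follows the Dirichlet form strategy of [QS].

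## 2. Preliminaries

Replacing $h_t(x)$ by $h_t(x-G_1t)-G_0t$, we assume from now on that $G_0=G_1=0$.

**Notation.** The letter $h$ without a time index denotes the bridge, and $u=h'$. We write $\|\cdot\|$ for the $L^2$ norm in all variables present (space and probability), and sd for standard deviation. The distance to $0$ in $\mathbb T$ is $|x|$, and $I(x,r)=\{y:|y-x|\le r\}$.

Let $s(y)=\frac12-\frac yL$ on $(0,L)$. This function is odd, and

$$s'=\delta_0-1/L,\qquad \mathbb E[h(y)u(x)]=s(y-x),\qquad \|\Pi_Ms\|_\infty\le1.$$

The gradient $\nabla$ is taken in $h$, with respect to the $L^2(\mathbb T)$ pairing. A functional is *regular* if it is smooth along trigonometric polynomials and its gradient is a finite measure, with the functional, these derivatives and the total variation of the gradient bounded polynomially in $\|h\|_\infty$. A *test function* is a polynomial in the Fourier coefficients of $\Pi u$.

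Let $(e_j)$ be the real trigonometric basis of the range of $\Pi_M$. For a vector field $Y$ with values in this range, put

$$\operatorname{div}Y=\sum_j\partial_{e_j}\langle Y,e_j\rangle+\langle h'',Y\rangle.$$

If $gY$ is unchanged by adding a constant to $h$, Gaussian integration by parts gives

$$\mathbb E[g\operatorname{div}Y]=-\mathbb E\langle\nabla g,Y\rangle. \tag{2.1}$$

With $M=1$, the generator of (1.1) is

$$\mathcal L=\tfrac\nu2\operatorname{div}\nabla+\langle G(\Pi u),\nabla\,\cdot\,\rangle.$$

The nonlinear drift preserves Lebesgue measure, because $\sum_je_je_j'=0$. It also preserves $\int(\Pi u)^2$. Hence the solution is global, $u_t$ is stationary, and the adjoint $\mathcal L^*$ is obtained by replacing $G$ with $-G$ (see [GP]).

For $T>0$, define

$$[V]_T=\sup_g\frac{\mathbb E[gV]}{\|\nabla g\|+T^{-1/2}\|g\|},$$

where $g$ runs over non-zero centred test functions. By (2.1), $[\operatorname{div}Y]_T\le\|Y\|$.

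**Lemma 1.** Let $V$ and $\Phi$ be regular functions of $\Pi u$, with $\mathbb EV=0$. Put

$$\mathcal I=\frac1{2T}\int_0^\infty e^{-a}\Big\|\int_0^{aT}V(u_\tau)d\tau\Big\|^2da.$$

Then

$$\Big\|\int_0^tV(u_\tau)d\tau\Big\|\le C\sqrt T\,[V]_T\qquad(t\le T), \tag{2.2}$$

$$|\mathbb E[V\Phi]|\le C\sqrt{\mathcal I}\,\big(T^{-1/2}\operatorname{sd}\Phi+[\mathcal L^*\Phi]_T\big). \tag{2.3}$$

*Proof.* Let $\psi=(T^{-1}-\mathcal L)^{-1}V$. It is centred, and smooth by elliptic regularity. Stationarity gives $\mathcal I=\mathbb E[V\psi]$.

The martingale $\psi(u_t)-\psi(u_0)-\int_0^t\mathcal L\psi$ has second moment $\nu t\|\nabla\psi\|^2$. Dividing by $t$ and letting $t\to0$ gives $\nu\|\nabla\psi\|^2=-2\mathbb E[\psi\mathcal L\psi]$. Therefore

$$\mathcal I=T^{-1}\|\psi\|^2+\tfrac\nu2\|\nabla\psi\|^2.$$

Polynomials are dense in the Gaussian Sobolev space, so we may take $g=\psi$ in $[\,\cdot\,]_T$. This gives $\mathcal I\le C[V]_T^2$. The martingale decomposition bounds the left side of (2.2) by $3\|\psi\|+\sqrt{\nu T}\|\nabla\psi\|\le C\sqrt{T\mathcal I}$. Finally, (2.3) follows from $\mathbb E[V\Phi]=\mathbb E[\psi\,(T^{-1}-\mathcal L^*)\Phi]$. ∎

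## 3. Moving the cutoff

A *filter* is an even real kernel $\varrho\in L^2(\mathbb T)$ with integral $1$, acting by convolution. Put $v(\varrho)=\operatorname{Var}(\varrho u(x))$, which is convex in $\varrho$. We use $\Pi$, with $v(\Pi)=2$, and the boxes $A_r=(2r)^{-1}1_{I(0,r)}$, with $v(A_r)\le1/(2r)$.

Define

$$P_v(a)=a^2-v,\qquad R=G-\lambda P_2,\qquad R_v(a)=\mathbb ER(a+\sqrt{2-v}\,\mathcal N)\quad(0\le v\le2).$$

Both families $K=P,R$ satisfy $\partial_vK_v=-\frac12K_v''$.

We have $\mathbb ER_v^{(j)}(\sqrt v\mathcal N)=0$ for $j=0,1,2$, and $R_v'''$ grows polynomially, uniformly in $v$. Repeated use of the mean value theorem gives, for some $n$,

$$|R_v^{(j)}(a)|\le C(|a|+\sqrt v)^{3-j}(1+|a|)^n,\qquad j=0,1,2. \tag{3.1}$$

For a finite measure $p$, put

$$\mathcal A_K(\varrho,p)=\int K_{v(\varrho)}(\varrho u)\;\varrho p\,dx.$$

Given filters $\varrho_0$ and $\varrho_1$, put $\varrho_\tau=(1-\tau)\varrho_0+\tau\varrho_1$ and $\kappa=s*(\varrho_1-\varrho_0)$. Define the antisymmetric form

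$$\mathcal B_K(\varphi,p)=\int_0^1\!\!\int K'_{v(\varrho_\tau)}(\varrho_\tau u)\,\big(\kappa\varphi\cdot\varrho_\tau p-\varrho_\tau\varphi\cdot\kappa p\big)\,dx\,d\tau.$$

When $K=R$ we require $v(\varrho_0),v(\varrho_1)\le2$.

**Lemma 2.** Let $f$ and $g$ be regular, with $g\nabla f$ unchanged by adding constants to $h$. Then

$$\mathbb E\big[g\big(\mathcal A_K(\varrho_1,\nabla f)-\mathcal A_K(\varrho_0,\nabla f)\big)\big]=-\mathbb E\,\mathcal B_K(\nabla g,\nabla f).$$

*Proof.* First suppose that both filters lie in the range of $\Pi_M$, and freeze the higher modes of $h$. Put $p=\nabla f$ and define $Y$ by $\langle Y,\varphi\rangle=\mathcal B_K(\varphi,p)$. We compute $\operatorname{div}Y$ under the $\tau$-integral. A dot denotes $\partial_\tau$, so that $\kappa'=\dot\varrho$.

Derivatives falling on $p$ contribute nothing, since the Hessian is symmetric and $\mathcal B_K$ is antisymmetric. The term $\langle h'',Y\rangle$ contributes

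$$\int K'(\varrho u)\,\dot\varrho u\,\varrho p-\int\big(K(\varrho u)\big)'\kappa p=\int K'(\varrho u)\,\dot\varrho u\,\varrho p+\int K(\varrho u)\,\dot\varrho p.$$

In Fourier variables one checks that

$$\sum_j(\varrho e_j)'\varrho e_j=0,\qquad \sum_j(\varrho e_j)'\kappa e_j=-\dot v/2.$$

So derivatives falling on $K'$ contribute $-\frac12\dot v\int K''(\varrho u)\varrho p$. The sum of these terms is $\partial_\tau\mathcal A_K(\varrho_\tau,p)$. Now apply (2.1).

For general filters, apply this to $\Pi_M\varrho_0$ and $\Pi_M\varrho_1$. As $M\to\infty$, the kernels $\varrho_\tau$ converge in $L^2$, the kernel $\kappa$ converges uniformly, and the fields $\varrho_\tau u$ converge in all moments. Both sides therefore converge. ∎

A *step at scale $r$* is the pair $(A_{r/2},A_r)$, where $r\le L/4$ is a power of $2$. We also count $(\Pi,A_{1/4})$ as a step at scale $1/4$, and call it the *first step*. For $P$ we use the first step and the box steps with $r\le1/4$. For $R$ we use the first step and the box steps with $r\ge1/2$.

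**Lemma 3.** Consider one of these steps, at scale $r$. Let $p$ be a random measure with $|p|(I(x,r))\le Q(x)$. Assume that each $Q(x)$ is a positive functional of $h$, smooth along trigonometric polynomials, and that $\log Q(x)$ is $2r^{-1/2}$-Lipschitz in $\|\cdot\|_\infty$. Then for every random $\varphi\in L^2(\mathbb T)$,

$$|\mathbb E\mathcal B_P(\varphi,p)|\le Cr^{-1/2}\|\varphi\|\|Q\|,\qquad |\mathbb E\mathcal B_R(\varphi,p)|\le Cr^{-1}\|\varphi\|\|Q\|.$$

*Proof.* Fix $\tau$, and let $\omega=(1+\sqrt r|\varrho_\tau u|)^{2n+4}$. We have $rv(\varrho_\tau)\le1$. By (3.1), the derivatives evaluated at $\varrho_\tau u$ satisfy $|P_v'|^2\le Cr^{-1}\omega$ and $|R_v'|^2\le Cr^{-2}\omega$. Also $\|\varrho_\tau\varphi\|\le\|\varphi\|$ and $\|\kappa\varphi\|\le Cr\|\varphi\|$.

Let $\omega^*=(\mathcal M\omega^2)^{1/2}\ge\omega$, where $\mathcal M$ is the Hardy–Littlewood maximal operator. By Cauchy–Schwarz it suffices to prove

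$$\int\omega\,\big(r^2|\varrho_\tau p|^2+|\kappa p|^2\big)\le C\int\omega^*Q^2, \tag{3.2}$$

$$\mathbb E[\omega^*(x)Q(x)^2]\le C\,\mathbb E[Q(x)^2]. \tag{3.3}$$

*Proof of (3.2).* For a box step, $r\varrho_\tau$ and $\kappa$ are bounded by $1$ and supported in $I(0,r)$. So the bound holds pointwise.

For the first step, let $\chi(\xi)=1_{[-1,1]}(\xi)\frac{\pi\xi/2}{\sin(\pi\xi/2)}$. Then $\varrho_\tau p$ and $\kappa p$ are obtained from $A_{1/4}p$ by the Fourier multipliers

$$(1-\tau)\chi+\tau\qquad\text{and}\qquad(1-\chi)/(2\pi i\xi).$$

Both are bounded and of bounded variation. They are therefore integrals, against finite measures, of the identity and modulated Riesz projections. The weight $\omega^*$ is an $A_1$ weight with an absolute constant [CR]. Hence the Riesz projection is bounded on $L^2(\omega^*)$ with an absolute constant [HMW]. Since $|A_{1/4}p|\le2Q$, this proves (3.2).

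*Proof of (3.3).* By Fatou's lemma we may replace $u$ by $\eta=\Pi_Mu$ in $\omega$, provided the bound is uniform in $M$. Freeze the higher modes. Then $\eta$ is a standard Gaussian vector, and weighting by $Q(x)^2$ tilts its law by $e^{\Lambda}$, where $\Lambda=2\log Q(x)$.

The number $(\varrho_\tau\nabla_\eta\Lambda)(z)$ is the derivative of $\Lambda$ when $h$ moves in the direction $\Pi_M\varrho_\tau s(\cdot-z)$. This direction has supremum norm at most $1$. Thus $\nabla_\eta\Lambda$ lies in the closed convex set

$$\mathcal C=\{e:\|\varrho_\tau e\|_\infty\le4r^{-1/2}\}.$$

Run the stationary Langevin diffusion with drift $-\eta+\nabla_\eta\Lambda$, and the Ornstein–Uhlenbeck process with drift $-\eta$. Use the same initial point and the same noise. Their difference is $\int_0^te^{-(t-t')}\nabla_\eta\Lambda\,dt'$, which lies in $\mathcal C$. Letting $t\to\infty$ along a subsequence couples the tilted vector to a standard Gaussian vector $\eta_0$, with $\eta-\eta_0\in\mathcal C$.

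In this coupling $\omega\le C\omega_0$ everywhere, where $\omega_0$ is built from $\eta_0$. Spatial stationarity and the $L^2$ maximal theorem give $\mathbb E\,\omega_0^*(x)^4\le C\,\mathbb E\,\omega_0(x)^4\le C$. This proves (3.3). ∎

## 4. The corrector

Fix $1\le\ell\le L$. Put $U(x)=\ell^{-3/2}(L/\pi)^2\sin^2(\pi x/L)$ if $\ell<L$, and $U=0$ if $\ell=L$. In both cases $U(0)=0$ and

$$\tfrac25\tfrac{|x|^2}{\ell^2}-1\le\tfrac{U(x)}{\sqrt\ell}\le\tfrac{|x|^2}{\ell^2},\qquad |U'(x)|\le2\ell^{-3/2}|x|,\qquad|U''|\le2\ell^{-3/2}. \tag{4.1}$$

Let $\beta$ be an independent copy of $h$. Put $w=h+\beta$ and $U_y=U(\cdot-y)$. Let $X_y$ be the almost surely unique maximiser of $w-U_y$. For a probability density $k\in L^2(\mathbb T)$, define

$$f_y(h)=\mathbb E_\beta\max(w-U_y),\qquad f=\int k(y)f_y\,dy.$$

The gradient $q_y=\nabla f_y$ is the law of $X_y$ given $h$. Write $q=\nabla f$. For a mean-zero trigonometric polynomial $e$, the Cameron–Martin formula gives

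$$\partial_e\,\mathbb E_\beta\Psi(h+\beta)=\mathbb E_\beta[\langle e',\beta'\rangle\Psi(h+\beta)]. \tag{4.2}$$

It applies to higher derivatives as well, so $f_y$ and $f$ are regular.

If $a\ell<|X_y-y|\le2a\ell$, then by (4.1) $w$ oscillates by at least $(\frac25a^2-1)\sqrt\ell$ on $I(y,2a\ell)$. Gaussian tail bounds therefore give

$$\mathbb P(|X_y-y|>a\ell)\le Ce^{-ca}. \tag{4.3}$$

### 4.1 The gradient at scale $r$

For $r\le\ell/4$, define

$$\Gamma_y(x)=\max_{\mathbb T}(w-U_y)-\max_{I(x,r)}(w-U_y),\qquad Q_r(x)=\int k(y)\,\mathbb E_\beta e^{-\Gamma_y(x)/\sqrt r}\,dy.$$

Then $q(I(x,r))\le Q_r(x)$. Since $\Gamma_y(x)$ is $2$-Lipschitz in $h$, the function $Q_r$ satisfies the hypotheses of Lemma 3.

**Lemma 4.** For $0<r\le\ell/4$ we have $\|Q_r\|\le Cr^{3/4}\ell^{1/4}\|k\|$.

*Proof. Step 1: a wedge estimate.* Let $B_1,B_2$ be Brownian motions with variance $2$ per unit time and correlation $1/2$. We claim that for $b,S>0$,

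$$\mathbb P\big(B_i(z)\le b+z/\sqrt S\ \text{ for all }z\le S,\ i=1,2\big)\le C(b/\sqrt S)^{3/2}. \tag{4.4}$$

By scaling, take $S=1$ and $b$ small. A linear map turns the problem into one for planar Brownian motion with constant drift in a wedge of angle $2\pi/3$, started within $O(b)$ of the tip.

Without drift, the probability of surviving in a wedge of angle $\alpha$ until time $1$ is $O(b^{\pi/\alpha})$ [Sp]. By conformal invariance, the same bound holds for surviving until the exit from the unit disc. Girsanov's theorem accounts for the drift by a factor at most $Ce^{C|B(1)|}$. The conditional expectation of this factor at the earlier of the two times is bounded. This proves (4.4).

*Step 2: two replicas.* Take $y=0$, fix $x$, and put $a=1+|x|/\ell$. Let $w_i=h+\beta_i$ for independent copies $\beta_1,\beta_2$ of $\beta$, and let $\Gamma^1,\Gamma^2$ be the corresponding gaps. Let $O=\sum_i\operatorname{osc}_{I(x,r)}(w_i-U)$. The event $\{\Gamma^1+\Gamma^2\le b\}$ is contained in

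$$\mathcal E=\{(w_i-U)(z)\le(w_i-U)(z')+b+O\ \text{ for all }z\in\mathbb T,\ z'\in I(x,r),\ i=1,2\}.$$

Taking $z=0$ and $z'=x$ shows that

$$\mathbb P(\mathcal E)\le e^{(b-U(x))/\sqrt\ell}\;\mathbb E\big[e^{(w_1(x)-w_1(0))/\sqrt\ell}\,e^{O/\sqrt\ell}\,1_{\mathcal E}\big].$$

Remove the first exponential in the expectation by a Cameron–Martin shift. This costs a factor at most $e^a$, and adds to each $w_i$ a deterministic function of slope at most $2\ell^{-1/2}$. On $I(x,\ell)$, the deterministic part of $w_i-U$ now has slope at most $S^{-1/2}$, where $S=\ell/(16a^2)$.

Keep only the constraints with $z'=x\pm r$ and $z$ between $x\pm r$ and $x\pm(r+S)$. They involve an arc of length at most $5L/8$. On such an arc, bridge increments have bounded density with respect to Brownian increments.

For Brownian increments, the left, middle and right parts of the arc are independent, and $O$ depends only on the middle part. Apply (4.4) on both sides. The shifted expectation is at most

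$$C\,\mathbb E\big[e^{O/\sqrt\ell}(b+O)^3S^{-3/2}\big]\le Ce^{Ca}(b+\sqrt r)^3\ell^{-3/2}.$$

Here we used that $O/\sqrt r$ is at most $Ca$ plus a variable with Gaussian tails. By (4.1),

$$\mathbb P(\Gamma^1+\Gamma^2\le b)\le Ce^{-2a}\,e^{b/\sqrt\ell}(b+\sqrt r)^3\ell^{-3/2}.$$

Integrate against $r^{-1/2}e^{-b/\sqrt r}db$, using $\sqrt r\le\sqrt\ell/2$. This gives

$$\mathbb E\big(\mathbb E_\beta e^{-\Gamma_0(x)/\sqrt r}\big)^2\le C(r/\ell)^{3/2}e^{-2|x|/\ell}.$$

Minkowski's inequality in $y$ and Young's convolution inequality finish the proof. ∎

By Lemmas 3 and 4, a step at scale $r\le\ell/4$ satisfies

$$|\mathbb E\mathcal B_P(\varphi,q)|\le Cr^{1/4}\ell^{1/4}\|k\|\|\varphi\|,\qquad|\mathbb E\mathcal B_R(\varphi,q)|\le Cr^{-1/4}\ell^{1/4}\|k\|\|\varphi\|. \tag{4.5}$$

Let $r_*$ be the largest power of $2$ not exceeding $\ell/4$. The first bound is summable along the chain $\Pi,A_{1/4},A_{1/8},\dots$. The second is summable along the chain $\Pi,A_{1/4},A_{1/2},\dots,A_{r_*}$.

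### 4.2 Spatial decorrelation

**Lemma 5.** (a) If $\xi_y$ depends only on the increments of $(h,\beta)$ in $I(y,d)$, then

$$\operatorname{sd}\int k(y)\xi_y\,dy\le2\sqrt d\,\|k\|\sup_y\|\xi_y\|.$$

(b) Let $\Xi_y$ be random fields on $\mathbb T$. Suppose that, for every $a\ge1$, the restriction of $\Xi_y$ to $I(y,a\ell)$ depends only on the increments in $I(y,2a\ell)$, and that $\sup_{I(y,a\ell)}|\Xi_y|$ has $L^4$ norm at most $\epsilon a^2$. Then

$$\operatorname{sd}\int k(y)\,\Xi_y(X_y)\,dy\le C\epsilon\sqrt\ell\,\|k\|.$$

*Proof.* (a) Identify the first Gaussian chaos with pairs of mean-zero functions in $L^2(\mathbb T)$. Let $\pi_y$ project onto the span of the increments in $I(y,d)$.

Suppose $d\le L/4$. Subtracting the mean from a function supported in $I(y,d)$ at most halves its squared norm. Hence $\|\pi_y\varphi\|^2\le2\|\varphi1_{I(y,d)}\|^2$, and so $\int\pi_y\,dy\le4d$. This last bound is trivial when $d>L/4$.

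On the $j$-th chaos, the corresponding conditional expectation $E_y$ acts as $\pi_y^{\otimes j}\le\pi_y\otimes\mathrm{Id}$. Thus $\int\|E_y\xi\|^2dy\le4d\|\xi\|^2$ for every centred $\xi$. The claim follows by duality and Cauchy–Schwarz.

(b) Let $X_y^j$ maximise $w-U_y$ on $I(y,2^j\ell)$. Write $\Xi_y(X_y)$ as $\Xi_y(X_y^0)$ plus the differences $\Xi_y(X_y^j)-\Xi_y(X_y^{j-1})$. The $j$-th difference vanishes unless $|X_y-y|>2^{j-1}\ell$. By (4.3), its norm is at most $C\epsilon4^je^{-c2^j}$. Apply (a) with $d=2^{j+1}\ell$ and sum over $j$. ∎

### 4.3 Approximate conservation

For smooth $\varphi$, let $\zeta_\varphi=s*(\varphi\beta')$. Thus

$$\zeta_\varphi(x)-\zeta_\varphi(y)=\int_y^x\varphi\,d\beta-\frac{x-y}L\int_{\mathbb T}\varphi\,d\beta, \tag{4.6}$$

where we use the shorter arc from $y$ to $x$. By integration by parts, $(\varphi,\beta)\mapsto\zeta_\varphi$ is a bounded bilinear map $C^1\times C^0\to C^0$.

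**Lemma 6.** For every test function $g$ and every smooth $\varphi$,

$$\lim_{r\to0}\mathbb E[g\,\mathcal A_P(A_r,q_y)]=\mathbb E\big[g\,\big((U_y')^2-\zeta_{U_y''}\big)(X_y)\big], \tag{4.7}$$

$$\lim_{r\to0}\mathbb E[f_y\,\mathcal A_P(A_r,\varphi)]=\mathbb E\,\zeta_\varphi(X_y). \tag{4.8}$$

The expectations on the left are bounded uniformly in $r$ and $y$.

*Proof.* Take $y=0$ and write $X=X_0$. Let $D_x$ and $D_x^\varrho$ differentiate in $h$ in the directions $s(\cdot-x)$ and $\varrho s(\cdot-x)$ respectively.

*Step 1: integration by parts.* Let $\varrho=\Pi_MA_r$. Two Gaussian integrations by parts give

$$\mathbb E[P_{v(\varrho)}(\varrho u(x))\,\Psi]=\mathbb E[(D_x^\varrho)^2\Psi].$$

By (4.2),

$$\int\varrho\varphi(x)\,(D_x^\varrho)^2f_0\,dx=\mathbb E_\beta\big[\big(\varrho s*(\varrho\varphi\cdot\varrho\beta')\big)(X)\big]. \tag{4.9}$$

Let $M\to\infty$ and then $r\to0$. On $C^0$, the operator $\Pi_MA_r$ tends to $A_r$ in norm, and the contractions $A_r$ tend strongly to the identity. So (4.9) tends to $\mathbb E_\beta\zeta_\varphi(X)$. This proves (4.8).

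Since $s'=\delta_0-1/L$ and higher derivatives are symmetric,

$$\partial_xD_x^\varrho g=-\varrho\nabla g(x),\qquad (D_x^\varrho)^j(\varrho q_0)(x)=-\tfrac1{j+1}\partial_x\big[(D_x^\varrho)^{j+1}f_0\big]\quad(j=1,2).$$

Take $\Psi=g\,\varrho q_0(x)$, expand by the Leibniz rule, and integrate in $x$. The term with both derivatives on $\varrho q_0$ integrates to zero. After an integration by parts in the cross term, we get

$$\mathbb E[g\,\mathcal A_P(\varrho,q_0)]=\mathbb E\int\big[\varrho q_0\,(D_x^\varrho)^2g-\varrho\nabla g\,(D_x^\varrho)^2f_0\big]dx.$$

This formula and (4.9) give the uniform bounds. They also show that the limit in (4.7) is

$$\mathbb E\big[D_X^2g-\zeta_{\nabla g}(X)\big]. \tag{4.10}$$

*Step 2: the derivative vanishes at the maximum.* We show that for smooth $\psi$ and every test function $g$,

$$\mathbb E[\psi(X)D_Xg]=\mathbb E\big[g\,(\psi U'-\zeta_{\psi'})(X)\big]. \tag{4.11}$$

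For $\alpha>0$, let $\rho$ be the probability density proportional to $e^{\alpha(\Pi_Mw-U)}$. The identity $\int(\psi\rho)'=0$ reads

$$\int\rho\,\big(\alpha^{-1}\psi'+\psi\,\Pi_Mw'-\psi U'\big)=0.$$

Multiply by $g$ and take expectations. Integrate $\Pi_Mw'(x)$ by parts in both $h$ and $\beta$. Since $\Pi_Ms$ is odd, each of the two derivatives of $\rho(x)$ equals $\alpha\rho(x)(\Pi_Ms*\rho)(x)$.

Let $M\to\infty$. Then $\Pi_Mw\to w$ uniformly, almost surely, so $\rho$ becomes proportional to $e^{\alpha(w-U)}$. Dominated convergence gives

$$\mathbb E\int\rho\,\big[\psi D_xg+g\,\big(2\alpha\psi\,(s*\rho)+\alpha^{-1}\psi'-\psi U'\big)\big]dx=0. \tag{4.12}$$

On the other hand, integration by parts in $\beta$ gives

$$\mathbb E_\beta\int\rho\,\zeta_{\psi'}=\alpha\,\mathbb E_\beta\int\psi'\,\big(s^2*\rho-(s*\rho)^2\big)=2\alpha\,\mathbb E_\beta\int\psi\rho\,(s*\rho).$$

The last equality uses $(s^2)'=-2s/L$ and $(s*\rho)'=\rho-1/L$. Substitute this into (4.12) and let $\alpha\to\infty$. Then $\rho\to\delta_X$ weakly, and we obtain (4.11).

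*Step 3.* Write $D_xg=\sum_jg_j\psi_j(x)$, a finite sum with test functions $g_j$ and trigonometric polynomials $\psi_j$. Apply (4.11) to each pair and use $\sum_jg_j\psi_j'=-\nabla g$. This shows that (4.10) equals $\mathbb E[U'(X)D_Xg]$. One more application of (4.11), with $\psi=U'$, gives (4.7). ∎

### 4.4 The main estimate

Let $F=\mathbb E[f\mid\Pi h]$. We regard $F$ as a function on the Galerkin space, with $F(\cdot+a)=F+a$ for constants $a$.

**Proposition 7.** Suppose that $T\le\ell^{3/2}$ or that $\ell=L$. Then

$$\operatorname{sd}(f-\langle k,h\rangle)\le C\ell\|k\|,\qquad \|\nabla F\|+\big[\langle G(\Pi u),\nabla F\rangle\big]_T\le C\ell^{1/4}\|k\|.$$

*Proof.* The first bound follows from Lemma 5(b) with $\Xi_y=w-w(y)-U_y$ and $\epsilon=C\sqrt\ell$.

Next, $\nabla F=\mathbb E[\Pi q\mid\Pi h]$, and Lemma 4 gives

$$\|\Pi q\|\le C\|A_{1/4}q\|\le C\|Q_{1/4}\|\le C\ell^{1/4}\|k\|.$$

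For a centred test function $g$,

$$\mathbb E[g\langle G(\Pi u),\nabla F\rangle]=\mathbb E\big[g\,\big(\lambda\mathcal A_P(\Pi,q)+\mathcal A_R(\Pi,q)\big)\big].$$

Apply Lemma 2 along the two chains. By (4.5), the steps contribute at most $C\ell^{1/4}\|k\|\|\nabla g\|$ in total. It remains to bound the two endpoints.

*The endpoint for $P$* is given by (4.7), and it vanishes if $\ell=L$. Otherwise, since $\mathbb E_\beta\zeta_{U_y''}(y)=0$, we may use (4.6). The field

$$\Xi_y(x)=U_y'(x)^2-\int_y^xU_y''\,d\beta$$

satisfies the hypotheses of Lemma 5(b) with $\epsilon=C/\ell$. The remaining term $L^{-1}(X_y-y)\int_{\mathbb T}U_y''d\beta$ has norm at most $C(\ell L)^{-1/2}$, and $L^{-1/2}\le\|k\|$. So this endpoint is at most

$$C\ell^{-1/2}\|k\|\|g\|\le C\ell^{1/4}\|k\|\,T^{-1/2}\|g\|.$$

*The endpoint for $R$* is $\mathbb E[g\int k(y)\Xi(X_y)dy]$, where

$$\Xi=A_{r_*}\big[R_{v(A_{r_*})}(A_{r_*}u)\big]. \tag{4.13}$$

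By (3.1), Lemma 5(b) applies with $\epsilon=C\ell^{-3/2}$. So this endpoint is at most $C\ell^{-1}\|k\|\|g\|$. This suffices when $T\le\ell^{3/2}$. When $\ell=L$, use the Gaussian Poincaré inequality $\|g\|\le L\|\nabla g\|$. ∎

## 5. Proof of Theorem 1

### 5.1 Upper bounds

Let $T\ge1$, $\ell=\ell_T$ and $t\le T$. By Itô's formula, $F(h_t)-F(h_0)$ is the sum of $\int_0^t\mathcal LF$ and a martingale of variance $\nu t\|\nabla F\|^2$. Proposition 7 and (2.2) give

$$\operatorname{sd}\langle k,h_t-h_0\rangle\le C\big(\ell+\sqrt T\ell^{1/4}\big)\|k\|\le C\sqrt T\,\ell^{1/4}\|k\|.$$

For $\mathsf D$, take $k=1/L$. For $\mathsf V$, take $k=A_{\ell/4}$ and use $\|h_t(0)-\langle k,h_t\rangle\|\le\sqrt\ell$. We obtain

$$\sup_{t\le T}t\,\mathsf D(t)\le CT\ell_T^{1/2},\qquad\sup_{t\le T}\mathsf V(t)\le CT\ell_T^{-1/2}. \tag{5.1}$$

### 5.2 An averaged lower bound

The constant mode of $W$ is independent of the process $u_t$. Hence $\mathsf V(t)\ge\nu t/L$ and $\mathsf D(t)\ge\nu$. This proves the lower bounds for bounded $L$. So assume $L\ge L_0$, and let $T\ge T_0$, where $L_0$ and $T_0$ are large constants.

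Let $k$ be the Fejér kernel

$$k(x)=\frac1L\sum_{|j|<m}\Big(1-\frac{|j|}m\Big)e^{2\pi ijx/L}.$$

It is an even probability density with $\|k\|^2\asymp m/L$. Let $\delta>0$ be a small absolute constant, fixed below. We distinguish two cases.

- If $T^{2/3}\le\delta L$, take $\ell=T^{2/3}$ and any integer $1\le m\le\delta L/\ell$.
- Otherwise, take $\ell=L$ and $m=1$.

In both cases $\ell\asymp\ell_T$ and $\Pi k=k$. Put

$$V=\langle k,G(\Pi u)\rangle,\qquad\phi(h)=f(h)+f(-h).$$

The functional $\phi$ is unchanged by adding constants to $h$. The linear parts in Proposition 7 cancel, so $\operatorname{sd}\phi\le C\ell\|k\|$. We claim that

$$|\mathbb E[\phi V]|\ge c\sqrt\ell\,\|k\|^2. \tag{5.2}$$

We have $V=\lambda\mathcal A_P(\Pi,k)+\mathcal A_R(\Pi,k)$. Apply Lemma 2 along the two chains, now with $g=\phi$ and with $k=\nabla\langle k,h\rangle$. Since $\mathcal B_K$ is antisymmetric, (4.5) applies with $\varphi=k$ and the measures $q(\pm h)$. So the steps contribute $O(\ell^{1/4}\|k\|^2)$.

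By Lemma 5(a), applied to the field (4.13), the endpoint for $R$ is at most $\operatorname{sd}\phi\cdot C\ell^{-1}\|k\|\le C\|k\|^2$. For the endpoint for $P$, use (4.8), the evenness of $P_v$, and translation invariance. The result is

$$\mathbb E[\phi V]=2\lambda\,\mathbb E\,\zeta_{k*k}(X_0)+O(\ell^{1/4}\|k\|^2). \tag{5.3}$$

Write $\varphi=k*k$ and $X=X_0$. Then

$$\varphi(0)=\|k\|^2,\qquad \|\varphi'\|_\infty\le2\pi(m/L)\|k\|^2,\qquad \|\varphi\|\le\|k\|.$$

In the first case, (4.3) and (4.6) give

$$\big|\mathbb E\zeta_\varphi(X)-\|k\|^2\,\mathbb E[\beta(X)-\beta(0)]\big|\le C\ell^{3/2}\|\varphi'\|_\infty+C\frac\ell L\|\varphi\|\le C\sqrt{\delta\ell}\,\|k\|^2.$$

In the second case $\zeta_\varphi=\beta/L$, and the left side is zero.

Since $h$ and $\beta$ are exchangeable and $U\ge0$,

$$\mathbb E[\beta(X)-\beta(0)]=\tfrac12\mathbb E[w(X)-w(0)]\ge\tfrac12\mathbb E\big(w(\ell/2)-w(0)-U(\ell/2)\big)_+\ge c\sqrt\ell.$$

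Choose $\delta$ small, and then $L_0$ and $T_0$ large. Since $\lambda\ne0$, (5.3) gives (5.2).

Now apply (2.3) with $\Phi=\mathbb E[\phi\mid\Pi h]$. Proposition 7, used for both $G$ and $G(-\,\cdot)$, gives

$$T^{-1/2}\operatorname{sd}\Phi+[\mathcal L^*\Phi]_T\le C\ell^{1/4}\|k\|.$$

Hence $\mathcal I\ge c\sqrt\ell\|k\|^2$. Equation (1.1) gives

$$\langle k,h_t-h_0\rangle-\int_0^tV\,d\tau=\tfrac\nu2\int_0^t\langle k,h_\tau''\rangle\,d\tau+\sqrt\nu\langle k,W_t\rangle.$$

Since $\langle k,h''\rangle=\operatorname{div}k$, (2.2) bounds the norm of the right side by $C\sqrt t\|k\|$. After enlarging $L_0$ and $T_0$, we conclude that

$$\int_0^\infty e^{-a}\|\langle k,h_{aT}-h_0\rangle\|^2da\ge cT\sqrt\ell\,\|k\|^2. \tag{5.4}$$

### 5.3 Lower bounds at each time

Consider either of the pairs

$$\sigma(t)=\sqrt{t\mathsf D(t)},\quad\mu(t)=t^{1/2}\ell_t^{1/4},\qquad\text{or}\qquad\sigma(t)=\sqrt{\mathsf V(t)},\quad\mu(t)=t^{1/2}\ell_t^{-1/4}.$$

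For the first pair, take $m=1$ in (5.4). For the second, take the largest allowed $m$, so that $\|k\|^2\ge c/\ell$, and note that $\|\langle k,h_t-h_0\rangle\|^2\le\mathsf V(t)$ by Jensen's inequality. In both cases,

$$\int_0^\infty e^{-a}\sigma(aT)^2da\ge c\,\mu(T)^2\qquad(T\ge T_0).$$

Let $t\ge1$ and $T=\Theta t$ with $\Theta\ge T_0$. The height has stationary increments in time, so $\sigma$ is subadditive. With (5.1), this gives $\sigma(aT)\le a\Theta\sigma(t)+C\mu(t)$. Also $\mu(\Theta t)\ge\Theta^{1/3}\mu(t)$. Therefore

$$c\,\Theta^{1/3}\mu(t)\le\sqrt2\,\Theta\,\sigma(t)+C\mu(t).$$

Fixing $\Theta$ large gives $\sigma(t)\ge c\mu(t)$. This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

Fix $t$, $L$ and $\theta\neq0$, and put $b=2\lambda$. For $\tau<t$, let $\mathcal Z_\tau(y)>0$ be the fundamental solution of the stochastic heat equation from $(\tau,y)$ to $(t,0)$. In this section we use the notation

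$$J_\tau(h)=\frac1b\log\int e^{bh}\mathcal Z_\tau+\Big(\frac\lambda L+\frac{\lambda^3}3\Big)(t-\tau),\qquad\rho_\tau=\nabla J_\tau=\frac{e^{bh}\mathcal Z_\tau}{\int e^{bh}\mathcal Z_\tau},$$

$$f_\tau=\mathbb E_We^{i\theta J_\tau},\qquad q_\tau=\mathbb E_W\rho_\tau.$$

Then $f_\tau$ is regular, $|\nabla f_\tau|\le|\theta|q_\tau$, and $\log q_\tau(y)$ is $4$-Lipschitz in $\|\cdot\|_\infty$.

The Brownian bridge is invariant for $H$ modulo constants. By the Clark–Ocone formula [DGK, §2], $H_t(0)-\mathbb E[H_t(0)\mid H_0]=\int_0^t\langle q_\tau(H_\tau),dW_\tau\rangle$. Hence

$$\int_0^t\|q_\tau\|^2d\tau\le\sigma_t^2. \tag{6.1}$$

A superscript $M$ denotes the same objects with noise $\Pi_MW$. The chaos expansion gives $\mathcal Z^M_\tau\to\mathcal Z_\tau$ in $L^2$.

*Step 1: Itô's formula.* The function $f^M_\tau$ solves the backward Kolmogorov equation of the classical equation

$$dH=\big(\tfrac12H''+\lambda P_{v(\Pi_M)}(H')+\lambda^3/3\big)dt+\Pi_MdW.$$

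Let $h^M_\tau$ be $h_\tau$ plus an independent stationary solution of the linear equation in the range of $\Pi_M-\Pi$. Modulo constants, $h_\tau^M$ has the law of $\Pi_Mh$. By Itô's formula, $f^M_\tau(h^M_\tau)$ has drift $\lambda\mathcal R^M_\tau$, where

$$\mathcal R_\tau^M=\mathcal A_P(\Pi,\nabla f_\tau^M)-\int P_{v(\Pi_M)}(\Pi_Mu)\,\nabla f^M_\tau-\frac{b^2}{12}\,i\theta f^M_\tau. \tag{6.2}$$

In static expectations below, these terms are evaluated at $\Pi_Mh$.

*Step 2: the limit of the drift.* Let $g$ be a test function times $e^{-i\theta\bar h}$, where $\bar h$ is the spatial mean. We claim that

$$\lim_{M\to\infty}\mathbb E[g\mathcal R_\tau^M]=\mathbb E[g\,\mathcal A_P(\Pi,\nabla f_\tau)]-\lim_{r\to0}\mathbb E[g\,\mathcal A_P(A_r,\nabla f_\tau)]. \tag{6.3}$$

Integrate by parts twice in the middle term of (6.2) and in the last term of (6.3). Both take the form

$$i\theta\,\mathbb E\iint\tilde\varrho(x-y)\,(D_x^\varrho)^2\big[g\,e^{i\theta J}\rho(y)\big]\,dx\,dy,$$

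with $(\varrho,\tilde\varrho)=(\Pi_M,\delta_0)$ and $(A_r,A_r)$ respectively. We have

$$D_x^\varrho J=\langle\rho,\varrho s(\cdot-x)\rangle,\qquad D^\varrho_x\rho(y)=b\rho(y)\big(\varrho s(y-x)-D_x^\varrho J\big).$$

So the second derivative equals

$$\rho(y)\big[b^2(\varrho s(y-x))^2\,ge^{i\theta J}+\varrho s(y-x)\Psi_1(x)+\Psi_2(x)\big].$$

Here $\Psi_1$ and $\Psi_2$ are polynomials in $e^{i\theta J}$, in $g$ and its derivatives, and in $\varrho s*\rho$ and $(\varrho s)^2*\rho$. They are bounded by a polynomial in $\|\Pi u\|_\infty$. In both limits they converge in probability, uniformly in $x$, to the same continuous functions.

For $(\Pi_M,\delta_0)$ only $\Psi_2$ contributes, because $\Pi_Ms(0)=0$. For $(A_r,A_r)$ we have $A_rs(z)=z/(2r)-z/L$ on $[-r,r]$. Its average there is zero, and its mean square tends to $1/12$. So the second limit exceeds the first by $\frac{b^2}{12}i\theta\,\mathbb E[gf_\tau]$. This proves (6.3).

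*Step 3: the estimate.* Apply Lemmas 2 and 3 along the chain for $P$, with $Q(x)=|\theta|\,q_\tau(I(x,r))$. The Lipschitz condition holds because $r\le1/4$, and $\|Q\|\le2r|\theta|\|q_\tau\|$. Summing $r^{1/2}$ over the chain gives

$$\limsup_{M\to\infty}|\mathbb E[g\mathcal R^M_\tau]|\le C|\theta|\,\|q_\tau\|\,\|\nabla g\|. \tag{6.4}$$

Integrating by parts only in the modes of $\Pi_M-\Pi$ shows that

$$|\mathbb E[\mathcal R^M_\tau\mid\Pi h]|\le C_{\theta,L}(1+\|\Pi u\|_\infty)^2,$$

uniformly in $M$ and $\tau$. Hence (6.4) extends by density to all $g=e^{-i\theta\bar h}\tilde g(\Pi u)$ with $\tilde g$ in the Gaussian Sobolev space. The same bound lets us take the limit superior under the time integral.

*Step 4: conclusion.* Give $h_0$ an independent uniform spatial mean modulo $2\pi/|\theta|$. This does not change its increments, and it makes $h_\tau$ stationary modulo $2\pi/|\theta|$. Put

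$$g_\tau(h_\tau)=\mathbb E[e^{-i\theta h_0(0)}\mid h_\tau].$$

This is a bounded martingale for the time-reversed diffusion. Its quadratic variation gives $\int_0^t\|\nabla g_\tau\|^2d\tau\le1$. By Step 1,

$$\mathbb E\big[e^{-i\theta h_0(0)}\big(e^{i\theta h_t^M(0)}-f_0^M(h_0^M)\big)\big]=\lambda\int_0^t\mathbb E[g_\tau\mathcal R^M_\tau]\,d\tau.$$

By (6.1) and (6.4), the right side is at most $C\lambda|\theta|\sigma_t$ in modulus as $M\to\infty$.

The added modes have variance at most $1$ at each point. So replacing $h_t^M(0)$ by $h_t(0)$ in the first term, and $h_0(0)$ by $h_0^M(0)$ in the second, costs at most $2|\theta|$. The second term then converges to $\mathbb Ee^{i\theta(H_t(0)-H_0(0))}$. This proves Theorem 2. ∎
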